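\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage{indentfirst}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vc}[1]{\mathbf{#1}}
\newcommand{\mt}[1]{\mathsf{#1}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\Wh}{\mathcal{W}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\supp}{supp}
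\DeclareMathOperator{\cof}{\mathsf{cof}}

\begin{document}

\title{Stress-free interfaces and singular minimisers\\ for uniformly polyconvex energies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that two phases can meet at zero energy even when the energy density is smooth and uniformly polyconvex, so that its wells have no rank-one connections and support no microstructure. For maps from $\R^n$ to $\R^m$, with $n\geq2$ and $m$ large depending on $n$ only, we characterise the regions which martensite can occupy in such a state: they are the open sets on which a Hardy inequality holds. It follows that even the weakest form of the Hadamard jump condition fails for Lipschitz maps, and that homogeneous incompatibility does not imply incompatibility. The states we construct are absolute minimisers, singular exactly on the phase boundary. Hence Lipschitz minimisers of smooth uniformly polyconvex integrals can be singular already for $n=2$, and their singular set can have any Hausdorff dimension smaller than $n$.
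\end{abstract}

\section{Introduction}

This work is concerned with what the existence of a stress-free interface between two phases implies about the energy of a material. If the deformation gradient is constant on either side, the answer is the Hadamard jump condition: the two gradients differ by a rank-one matrix. The phases can then be layered as finely as one wishes, and the energy density cannot be strictly quasiconvex. This link between interfaces, microstructure and loss of convexity underlies the nonlinear elasticity theory of martensite \cite{BJ87}.

When one side of the interface is itself a complicated microstructure, the deformation is merely Lipschitz, and much less is known. Ball and Carstensen have a generalised jump condition in two dimensions, and point to the lack of one in three dimensions as an obstacle in the study of grain boundaries (see \cite{BC}, and \cite{BG} for recent work on such boundaries). Iwaniec, Verchota and Vogel \cite{IVV} showed that the polyconvex hulls of the gradients on the two sides of a plane need not be rank-one connected. In view of these examples, Della Porta \cite{DP} introduced the moving mask hypothesis, under which the interface sweeps through a frozen microstructure, and recovered from it a rank-one condition.

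For a single interface, a much weaker statement remained plausible. If two compact sets of gradients can coexist in a body, one expects that \emph{some} homogeneous microstructure mixes them. In the language of Ball and James \cite{BJ15}, homogeneous incompatibility should imply incompatibility. Kirchheim and Sz\'ekelyhidi \cite{KS} proved this for $2\times2$ matrices.

We prove that this is false in general, and we determine all the shapes for which it fails. Let $\Omega_M\subset\R^n$ be the open set occupied by martensite. We consider Lipschitz displacements $\vc z\colon\R^n\to\R^m$ which vanish outside $\Omega_M$, and whose gradient in $\Omega_M$ lies in a compact set $K$ not containing $\mt 0$. Our main result, Theorem~\ref{main}, says that such a state exists, with $K\cup\{\mt 0\}$ the set of minima of a \emph{smooth uniformly polyconvex} energy density $W$, if and only if
\begin{equation}
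\label{hardy}
\int_{\Omega_M}|\varphi|\dd\vc x\leq C\int_{\Omega_M}\dist(\vc x,\partial\Omega_M)\,|\nabla\varphi|\dd\vc x,\qquad\text{for all }\varphi\in C_c^\infty(\Omega_M).
\end{equation}
One can take $m$ depending on $n$ only. Half-spaces, exteriors of balls and complements of self-similar Cantor dusts all satisfy \eqref{hardy}. The necessity of \eqref{hardy} holds for every $m$, and for every set of wells which cannot self-accommodate.

The theorem also answers two basic questions of regularity theory. By Evans \cite{Evans}, minimisers of smooth uniformly quasiconvex integrals are smooth outside a closed set of measure zero. By Kristensen and Mingione \cite{KM}, this set has Hausdorff dimension less than $n$ if the minimiser is Lipschitz. For uniformly convex integrands far more is true: the singular set is empty if $n=2$, and has dimension less than $n-2$ otherwise (see \cite{Min}). To the best of our knowledge, it was not known whether either fact extends to quasiconvex or polyconvex integrands. Our maps have zero energy, so they are absolute minimisers, and their singular set is $\partial\Omega_M$. We thus obtain singular minimisers in two dimensions, and singular sets of every dimension in $[0,n)$ (Corollary~\ref{cor sing}). In particular, the theorem of \cite{KM} cannot be improved to a bound depending only on $n$ and $m$.

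The proof starts from an idea of \cite{IVV}: a combination of Jacobians can have a strict sign on one side of an interface on which the map vanishes. We obtain such combinations from a flow which carries volume to infinity, by a duality like that of Block and Weinberger \cite{BW}. The first new step is to divert this flow around small patches, and to use the minors relations between different patches. This forces every homogeneous microstructure to live near a single patch, where we can argue as \v Sver\'ak does in \cite{Sv}. The second new step is to add harmonic fields which encode the local geometry of $\Omega_M$. They place $K$ locally in smooth elliptic manifolds, as is needed for $W$ to be smooth.

The number of components that we use is large, and $K$ is not a finite union of crystallographic wells. We give a frame-indifferent version of the result on jump conditions in high dimension, but we do not decide the case of $3\times3$ matrices.

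The paper is organised as follows. Section~\ref{prelim} recalls the background on microstructures and minimisers, and fixes a Whitney decomposition. In Section~\ref{shape} we state the main theorem and prove that \eqref{hardy} is necessary. Section~\ref{energies} gives a criterion for a set to be the zero set of a smooth uniformly polyconvex function. Section~\ref{construction} contains the construction of $\vc z$. The consequences are drawn in Section~\ref{consequences}, and the last section lists what is left open.

\section{Preliminaries}
\label{prelim}

Throughout, $n\geq2$, and $C,\kappa$ denote positive constants which may change from line to line. The rows of $\nabla\vc z$ are the gradients of the components of $\vc z$, and $\mt 1$ is the identity matrix.

\subsection{Microstructures and minors}

We refer to \cite{Muller} for the facts in this subsection. The quasiconvex hull $K^{qc}$ of a compact set $K\subset\R^{m\times n}$ consists of the matrices $\mt F$ with $f(\mt F)\leq\max_Kf$ for all quasiconvex $f\colon\R^{m\times n}\to\R$. It is also the set of barycentres of homogeneous gradient Young measures supported on $K$. Following \cite{BJ15}, two disjoint compact sets are called \emph{incompatible} if every gradient Young measure on a connected domain which is supported on their union is supported on just one of them. They are \emph{homogeneously incompatible} if this holds for homogeneous gradient Young measures.

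We write $\vc M(\mt F)$ for the list of all $2\times2$ minors of $\mt F$, and call a linear combination $N$ of these minors a \emph{quadratic null Lagrangian}. Our examples are built from the expression
\[
[\mt A,\mt B]:=\tr\mt A\,\tr\mt B-\tr(\mt{AB})=\sum_{i,j}(A_{ii}B_{jj}-A_{ij}B_{ji}),\qquad\mt A,\mt B\in\R^{n\times n}.
\]
This is a quadratic null Lagrangian of $\mt F$ whenever the rows of $\mt A$ and $\mt B$ are fixed linear combinations of the rows of $\mt F$.

For a probability measure $\nu$ on $\R^{m\times n}$ with finite second moment, let $\bar\nu$ be its barycentre and $\Var\nu:=\int|\mt G-\bar\nu|^2\dd\nu$. We call $\nu$ \emph{admissible} if $\int\vc M\dd\nu=\vc M(\bar\nu)$. In this case every quadratic null Lagrangian $N$ satisfies
\begin{equation}
\label{minors}
\iint N(\mt G-\mt G')\dd\nu(\mt G)\dd\nu(\mt G')=2\int N(\mt G-\bar\nu)\dd\nu(\mt G)=0.
\end{equation}
Translates of admissible measures are admissible, and so are homogeneous gradient Young measures.

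We use the following consequence of compactness several times. Let $f_1,f_2$ be continuous on a compact set, with $f_1\geq0$. Then
\begin{equation}
\label{finsler}
f_2>0\text{ on }\{f_1=0\}\quad\Longrightarrow\quad\Lambda f_1+f_2>0\text{ everywhere, for }\Lambda\text{ large}.
\end{equation}

\subsection{Polyconvex energies and their minimisers}

\begin{definition}
\label{def W}
A function $W\in C^\infty(\R^{m\times n})$ is a regular polyconvex energy if $W\geq0$, $W(\mt F)\geq\kappa|\mt F|^2-C$, $|D^2W|\leq C$, and
\begin{equation}
\label{upc}
W(\mt F)=\gamma|\mt F|^2+g(\mt F,\vc M(\mt F))
\end{equation}
for some $\gamma>0$ and some real-valued convex function $g$.
\end{definition}

By Jensen's inequality, such an energy satisfies
\begin{equation}
\label{jensen}
\int W\dd\nu\geq W(\bar\nu)+\gamma\Var\nu,\qquad\text{for all admissible }\nu.
\end{equation}
Thus $W$ is uniformly quasiconvex, and the results of \cite{Evans,KM} apply to it. Its zero set is polyconvex and supports no admissible measures other than Dirac masses. In particular it has no rank-one connections.

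The \emph{singular set} of a map is the complement of the largest open set on which the map is $C^1$. Singular minimisers of smooth uniformly convex integrals exist for $n\geq3$ \cite{Necas,SY,MS16}. For $n=2$, the usual one-homogeneous ansatz is ruled out by a theorem of Phillips \cite{Phillips}. There are nowhere $C^1$ Lipschitz \emph{critical points} in two dimensions for quasiconvex \cite{MS03} and polyconvex \cite{Sz} integrands, and even such weak local minimisers \cite{KT}. By \cite{Evans}, none of these is a minimiser.

\subsection{Some preliminaries on Whitney cubes}
\label{whitney}

Let $\Omega_M\subset\R^n$ be open, with $\varnothing\neq\Omega_M\neq\R^n$, and let $\delta(\vc x):=\dist(\vc x,\R^n\setminus\Omega_M)$. For a closed cube $Q$ we denote by $\vc x_Q$ its centre, by $r_Q$ its side and by $|Q|$ its volume. We write $\lambda Q$ for the open concentric cube of side $\lambda r_Q$, and set
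\[
Q^*:=\tfrac54Q,\qquad\bxi_Q(\vc x):=\frac{\vc x-\vc x_Q}{r_Q},\qquad Q_0:=[-\tfrac12,\tfrac12]^n.
\]
Let $\Wh$ be the family of maximal dyadic cubes with $\dist(Q,\R^n\setminus\Omega_M)\geq10\sqrt n\,r_Q$. These cubes cover $\Omega_M$, have disjoint interiors, and satisfy
\begin{equation}
\label{w1}
7\sqrt n\,r_Q\leq\delta\leq25\sqrt n\,r_Q\qquad\text{on }6Q.
\end{equation}
Hence, if $6Q$ meets $6Q'$, then $r_{Q'}/r_Q\in\{\frac12,1,2\}$, and the relative position $\bxi_Q(Q')$ belongs to a finite list depending on $n$ only. Distinct cubes of $\Wh$ are \emph{adjacent} if they intersect. Since $Q^*$ extends by just $r_Q/8$ beyond $Q$, every other cube meeting $Q^*$ is adjacent to $Q$, and
\begin{equation}
\label{w2}
|\vc x-\vc x_{Q'}|\geq\tfrac14r_{Q'},\qquad\text{for all }\vc x\in Q^*,\ Q'\neq Q.
\end{equation}

\begin{definition}
A smooth map $\vc f$ on $\Omega_M$ has finite type of degree $e$ if the maps $\bxi\mapsto r_Q^{-e}\vc f(\vc x_Q+r_Q\bxi)$, restricted to $Q_0^*$, form a finite set as $Q$ ranges over $\Wh$.
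\end{definition}

By the finiteness of the relative positions, $\sum_Qr_Q^e\,\vc f_Q(\bxi_Q)$ has finite type of degree $e$ whenever the $\vc f_Q$ range over a finite subset of $C_c^\infty(6Q_0)$. Finite type is preserved by sums of maps of equal degree, by products, and by division by positive functions of finite type. A map of finite type of degree one satisfies $|\vc f|\leq C\delta$ and $|\nabla\vc f|\leq C$.

\section{The shape of the martensitic region}
\label{shape}

We can now state the main result.

\begin{theorem}
\label{main}
For every $n\geq2$ there exists $m_*=m_*(n)$ such that, for every open set $\Omega_M\subset\R^n$ with $\varnothing\neq\Omega_M\neq\R^n$, the following are equivalent.
\begin{enumerate}[\rm(i)]
\item The Hardy inequality \eqref{hardy} holds for some $C$.
\item For some $m$, there exist a compact set $K\subset\R^{m\times n}$ with $\mt 0\notin K^{qc}$, and a Lipschitz map $\vc z\colon\R^n\to\R^m$, such that
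\[
\vc z=\vc 0\quad\text{in }\R^n\setminus\Omega_M,\qquad\qquad\nabla\vc z\in K\quad\text{a.e. in }\Omega_M.
\]
\item Statement {\rm(ii)} holds with $m=m_*$, in such a way that $K\cup\{\mt 0\}$ is the zero set of a regular polyconvex energy $W$, the map $\vc z$ is $C^\infty$ in $\Omega_M$, and its singular set is $\partial\Omega_M$.
\end{enumerate}
\end{theorem}

\begin{remark}
\label{rk min}
The gradient of a Lipschitz map vanishes a.e. on its zero set. So in (iii) we have $W(\nabla\vc z)=0$ and $DW(\nabla\vc z)=\mt 0$ a.e. in $\R^n$. That is, $\vc z$ is stress-free, and is an absolute minimiser of $\int_\Omega W(\nabla\vc z)\dd\vc x$ on every bounded open set $\Omega$.
\end{remark}

\begin{remark}
The implication (ii)$\Rightarrow$(i) applies to the usual wells $K_M=\bigcup_iSO(3)\mt U_i$ whenever $\mt 1\notin K_M^{qc}$, for instance when the transformation changes volume. If $\vc y$ is Lipschitz, $\vc y(\vc x)=\vc x$ outside $\Omega_M$, and $\nabla\vc y\in K_M^{qc}$ a.e. in $\Omega_M$, then $\Omega_M$ satisfies \eqref{hardy}.
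\end{remark}

A convenient sufficient condition for \eqref{hardy} is the following condition of John type:
\begin{enumerate}
\item[(J)] there is $\kappa>0$ such that every point of $\Omega_M$ is the initial point of a $1$-Lipschitz curve $\boldsymbol\gamma\colon[0,\infty)\to\Omega_M$ with $\delta(\boldsymbol\gamma(t))\geq\kappa t$ for all $t$.
\end{enumerate}

For the proof of Theorem~\ref{main} we need two lemmas. Given a finite family $E\subset\Wh$, let $|E|:=\sum_{Q\in E}|Q|$, and let $\Per E$ be the sum of $\min\{|Q|,|Q'|\}$ over all adjacent pairs with $Q\in E$, $Q'\notin E$.

\begin{lemma}
\label{lem iso}
Each of the conditions {\rm(i)}, {\rm(ii)} and {\rm(J)} implies that
\begin{equation}
\label{iso}
|E|\leq C\Per E,\qquad\text{for all finite }E\subset\Wh.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\eta_0\in C_c^\infty(Q_0^*;[0,1])$ equal to $1$ on $Q_0$, and let $\eta:=\max_{Q\in E}\eta_0(\bxi_Q)$. This function is Lipschitz, has compact support in $E^*:=\bigcup_{Q\in E}Q^*$, equals $1$ on the cubes of $E$, and satisfies $\delta|\nabla\eta|\leq C$. The set $D:=E^*\setminus\bigcup_{Q\in E}Q$ is covered by cubes outside $E$ which are adjacent to cubes of $E$. Hence $|D|\leq C\Per E$.

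If (i) holds, we apply \eqref{hardy} to mollifications of $\eta$ and get $|E|\leq C|D|$.

If (ii) holds, there is a quasiconvex $f$ with $f\leq0$ on $K$ and $f(\mt 0)=1$. Since $|\vc z|\leq C\delta$, the gradient of $\eta\vc z$ is bounded independently of $E$. Therefore
\[
|E|\leq|E^*|\leq\int_{E^*}f(\nabla(\eta\vc z))\dd\vc x\leq\int_Df(\nabla(\eta\vc z))\dd\vc x\leq C|D|.
\]

If (J) holds, take $Q\in E$ and the curve starting at $\vc x_Q$. There is a last time $t$ at which it lies in a cube $Q_1\in E$, and $Q_1$ is adjacent to a cube outside $E$. We have $t\leq\kappa^{-1}\delta(\boldsymbol\gamma(t))\leq Cr_{Q_1}$, so that both $|\vc x_Q-\vc x_{Q_1}|$ and $\delta(\vc x_Q)$ are at most $Cr_{Q_1}$. Thus $Q\subset CQ_1$. Summing $|CQ_1|$ over the possible cubes $Q_1$ gives \eqref{iso}.
\end{proof}

\begin{lemma}
\label{lem flow}
If \eqref{iso} holds, there is a field $\vc v\colon\Omega_M\to\R^n$ of finite type of degree one with $\nabla\cdot\vc v\geq1$. Moreover, \eqref{hardy} holds.
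\end{lemma}

\begin{proof}
Give each adjacent pair one orientation $e=(Q,Q')$, and the weight $w_e:=\min\{|Q|,|Q'|\}$. For a finitely supported $a\colon\Wh\to\R$, we apply \eqref{iso} to $\{|a|>t\}$ and integrate in $t$. This gives
\[
\sum_Q|a_Q|\,|Q|\leq C\sum_ew_e|a_Q-a_{Q'}|.
\]
By the Hahn--Banach theorem there are numbers $t_e$, with $|t_e|\leq C$, such that $\sum_Qa_Q|Q|=\sum_et_ew_e(a_Q-a_{Q'})$ for all such $a$. In other words, the flow $t_ew_e$ has net outflow $|Q|$ at each $Q$. Let $d_0$ bound the number of cubes adjacent to a given one, and round each $t_e$ to a nearest multiple of $1/(2d_0)$. The $t_e$ now take finitely many values, and the net outflow $o_Q$ at $Q$ is at least $|Q|/2$.

Fix $b\in C_c^\infty(Q_0^*)$ with $b\geq0$, $\int b=1$ and $b>0$ on $Q_0$, and set $b_Q:=|Q|^{-1}b(\bxi_Q)$. For $e=(Q,Q')$, the function $b_Q-b_{Q'}$ has zero integral and compact support in $6Q$. So it is the divergence of $r_Q^{1-n}\vc Y_e(\bxi_Q)$, where $\vc Y_e\in C_c^\infty(6Q_0;\R^n)$ can be chosen to depend on $\bxi_Q(Q')$ only. The field
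\[
\sum_{e=(Q,Q')}t_ew_e\,r_Q^{1-n}\,\vc Y_e(\bxi_Q)
\]
has finite type of degree one, and its divergence is $\sum_Qo_Qb_Q\geq\frac12\min_{Q_0}b$. We take for $\vc v$ a multiple of it. Finally, \eqref{hardy} follows from $\int|\varphi|\leq-\int\vc v\cdot\nabla|\varphi|$ and $|\vc v|\leq C\delta$.
\end{proof}

The two lemmas show that each of (ii) and (J) implies (i). As (iii) contains (ii), it remains to deduce (iii) from the existence of $\vc v$. This takes the next two sections.

\section{From wells to energies}
\label{energies}

The following criterion reduces the construction of $W$ to two properties of its zero set. It is essential that the null Lagrangian in (B) may depend on the point $\mt A$. A single one, uniformly positive on all differences, would give $W^{2,2}$ regularity by the argument of \cite{Sv}.

\begin{proposition}
\label{criterion}
Let $K_0\subset\R^{m\times n}$ be compact and nonempty, and suppose that:
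\begin{enumerate}[\rm(A)]
\item every admissible measure supported on $K_0$ is a Dirac mass;
\item for each $\mt A\in K_0$ there exist a $C^\infty$ submanifold $\Sigma\subset\R^{m\times n}$, containing a neighbourhood of $\mt A$ in $K_0$, and a quadratic null Lagrangian $N_{\mt A}$, such that
\[
N_{\mt A}(\mt H)>0,\qquad\text{for all }\mt H\in(K_0-\mt A)\cup T_{\mt A}\Sigma,\ \mt H\neq\mt 0.
\]
\end{enumerate}
Then $K_0$ is the zero set of a regular polyconvex energy.
\end{proposition}

\begin{proof}
\emph{Step 1: a defining map.} Fix a smooth vector-valued map $\vc q$ which vanishes exactly on $K_0$ and equals $(1,\mt G)$ for large $|\mt G|$. For $\mt A\in K_0$, we multiply local defining equations of $\Sigma$ by a cut-off function. This gives a smooth compactly supported map $\vc P_{\mt A}$ which vanishes on $K_0$ and satisfies $\ker D\vc P_{\mt A}(\mt A)=T_{\mt A}\Sigma$. We claim that for some $k\in\mathbb N$
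\[
N_{\mt A}(\mt G-\mt F)+k|\vc P_{\mt A}(\mt G)-\vc P_{\mt A}(\mt F)|^2+k|\vc q(\mt G)-\vc q(\mt F)|^2\geq\tfrac1k|\mt G-\mt F|^2
\]
for all $\mt G$, and all $\mt F$ with $|\mt F-\mt A|<1/k$.

Suppose that $\mt F_k,\mt G_k$ violate this for each $k$. Along a subsequence, $(\mt G_k-\mt F_k)/|\mt G_k-\mt F_k|\to\mt H$ with $N_{\mt A}(\mt H)\leq0$. The increments of $\vc P_{\mt A}$ and $\vc q$ between $\mt F_k$ and $\mt G_k$ are $o(|\mt G_k-\mt F_k|)$. By the choice of $\vc q$, the $\mt G_k$ are bounded, and we may assume that $\mt G_k\to\mt B\in K_0$. If $\mt B\neq\mt A$, then $\mt H$ is a multiple of $\mt B-\mt A$. If $\mt B=\mt A$, then $D\vc P_{\mt A}(\mt A)\mt H=\vc 0$. Both cases contradict (B), and the claim follows.

Cover $K_0$ by finitely many of the balls so obtained, with centres $\mt A_i$, and let $\vc P$ consist of $\vc q$ and all the $\vc P_{\mt A_i}$. For each $\mt F$ in an open neighbourhood $\mathcal O$ of $K_0$ there is then a quadratic null Lagrangian $N$ such that
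\begin{equation}
\label{Pineq}
|\vc P(\mt G)-\vc P(\mt F)|^2\geq\kappa_1|\mt G-\mt F|^2-N(\mt G-\mt F),\qquad\text{for all }\mt G,
\end{equation}
with $\kappa_1>0$ independent of $\mt F$. The function $\phi:=|\vc P|^2$ vanishes exactly on $K_0$, and equals $1+|\mt G|^2$ for large $|\mt G|$.

\emph{Step 2: averages of $\phi$.} Let $\nu$ be admissible with barycentre $\mt F\in\mathcal O$. As $D^2\vc P$ is bounded, \eqref{minors} and \eqref{Pineq} give
\begin{align*}
\int\phi\dd\nu-\phi(\mt F)&=\int|\vc P(\mt G)-\vc P(\mt F)|^2\dd\nu+2\vc P(\mt F)\cdot\int\bigl(\vc P(\mt G)-\vc P(\mt F)\bigr)\dd\nu\\
&\geq\bigl(\kappa_1-C|\vc P(\mt F)|\bigr)\Var\nu.
\end{align*}
After shrinking $\mathcal O$ we thus have
\begin{equation}
\label{near}
\int\phi\dd\nu\geq\phi(\bar\nu)+\tfrac{\kappa_1}2\Var\nu,\qquad\text{if }\bar\nu\in\mathcal O.
\end{equation}
For the other admissible measures, there is $\kappa_2\in(0,1)$ such that
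\begin{equation}
\label{far}
\int\phi\dd\nu\geq\kappa_2\Bigl(1+\int|\mt G|^2\dd\nu\Bigr),\qquad\text{if }\bar\nu\notin\mathcal O.
\end{equation}
Indeed, consider a sequence $\nu_k$ for which the best constant tends to zero. Since $\phi\geq|\mt G|^2-C$, the second moments are bounded, and so $\int\phi\dd\nu_k\to0$. In particular the second moments outside a large ball tend to zero. A subsequence therefore converges to an admissible measure on $K_0$ with barycentre outside $\mathcal O$, contradicting (A).

\emph{Step 3: the envelope.} Let $\gamma:=\frac12\min\{\kappa_1,\kappa_2\}$ and
\[
W_1(\mt F):=\inf\Bigl\{\int\phi\dd\nu-\gamma\Var\nu\colon\nu\text{ admissible},\ \bar\nu=\mt F\Bigr\}.
\]
By \eqref{near} and \eqref{far}, $W_1=\phi$ in $\mathcal O$, and $W_1\geq\frac{\kappa_2}2(1+|\mt F|^2)$ outside $\mathcal O$. Moreover $W_1$ has the form \eqref{upc}, with
\[
g(\mt F,\vc Z):=\inf\Bigl\{\int(\phi-\gamma|\mt G|^2)\dd\nu\colon\bar\nu=\mt F,\ \int\vc M\dd\nu=\vc Z\Bigr\}.
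\]
This function is convex and bounded below. It is finite because the points $(\mt G,\vc M(\mt G))$ lie in no half-space: an affine function of them is affine along rank-one lines, and so is constant if it is bounded below.

As in \cite{BKK}, we can also write $W_1(\mt F)$ as the infimum of $\int(\phi(\mt F+\mt H)-\gamma|\mt H|^2)\dd\nu(\mt H)$ over admissible $\nu$ with $\bar\nu=\mt 0$. Since $D^2\phi$ is bounded, this shows that $W_1-C|\mt F|^2$ is concave.

\emph{Step 4: smoothing.} Let $W_\eps$ be a standard mollification of $W_1$. For fixed $\mt H$, the list $\vc M(\mt F-\mt H)$ is an affine function of $(\mt F,\vc M(\mt F))$. Hence $W_\eps$ has the form \eqref{upc} with the same $\gamma$. Its Hessian is bounded above, and has non-negative diagonal entries by rank-one convexity, so it is bounded. Also, $W_\eps>0$ outside $K_0$.

Take $\chi\in C_c^\infty(\mathcal O;[0,1])$ equal to $1$ near $K_0$, and set
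\[
W:=\chi\phi+(1-\chi)W_\eps=W_\eps+\chi(\phi-W_\eps).
\]
The last term tends to zero in $C^2$ as $\eps\to0$. For small $\eps$ its sum with $\frac\gamma2|\mt F|^2$ is therefore convex, and $W$ satisfies \eqref{upc} with $\gamma/2$ in place of $\gamma$. The other conditions of Definition~\ref{def W} are inherited from $\phi$ and $W_\eps$, and $\{W=0\}=K_0$.
\end{proof}

\section{Construction of the stress-free state}
\label{construction}

In this section we assume (i), and $\vc v$ is the field given by Lemmas~\ref{lem iso} and~\ref{lem flow}. The map $\vc z$ has two groups of components. The first is built from $\vc v$, and confines any admissible measure to a small part of $K$. The second provides coordinates on that part.

\subsection{Colours and patches}

For distinct $Q,Q'\in\Wh$ let $\omega(Q,Q'):=r_Qr_{Q'}/|\vc x_Q-\vc x_{Q'}|^2$. Note that $\omega\leq4$.

\begin{lemma}
\label{lem omega}
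There is $C_0=C_0(n)$ such that $\sum_{Q'\neq Q}\omega(Q,Q')^{n+1}\leq C_0$ for every $Q\in\Wh$, and
\[
r_Q\leq C_0|\vc x-\vc x_{Q'}|,\qquad\frac{r_Qr_{Q'}}{|\vc x-\vc x_{Q'}|^2}\leq C_0\,\omega(Q,Q'),\qquad\text{for all }\vc x\in Q^*,\ Q'\neq Q.
\]
\end{lemma}

\begin{proof}
The centres of the cubes $Q'\neq Q$ of side $r'=tr_Q$ lie on a lattice of spacing $r'$, at distance at least $\frac12\max\{r_Q,r'\}$ from $\vc x_Q$. Their contribution to the sum is thus at most
\[
C(r_Qr')^{n+1}(r')^{-n}\max\{r_Q,r'\}^{-n-2}\leq C\min\{t,t^{-1}\},
\]
which is summable over dyadic $t$. Next, \eqref{w1} and \eqref{w2} give
\[
7\sqrt n\,r_Q\leq\delta(\vc x)\leq\delta(\vc x_{Q'})+|\vc x-\vc x_{Q'}|\leq C|\vc x-\vc x_{Q'}|.
\]
This is the first inequality. It implies $|\vc x_Q-\vc x_{Q'}|\leq C|\vc x-\vc x_{Q'}|$, and hence the second.
\end{proof}

Call two distinct cubes \emph{close} if $6Q\cap6Q'\neq\varnothing$ or $C_0\,\omega(Q,Q')>(2n^2)^{-1}$. By Lemma~\ref{lem omega}, the number of cubes close to a given one is bounded in terms of $n$. A greedy colouring therefore splits $\Wh$ into classes $\Wh_c$, some possibly empty, such that cubes of the same colour $c$ are never close. The number of colours depends on $n$ only.

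Let $\rho:=1/300$, and fix finitely many points $\vc a_j\in Q_0$ such that the open balls $B(\vc a_j,\rho)$ cover $Q_0$. For an index $\alpha=(c,j)$ and $0<t\leq30$ we define the \emph{patch}
\[
V_\alpha(t):=\bigcup_{Q\in\Wh_c}B_{Q,j}(t),\qquad B_{Q,j}(t):=\{\vc x\colon|\bxi_Q(\vc x)-\vc a_j|<t\rho\}.
\]
Each ball $B_{Q,j}(t)$ is compactly contained in $Q^*$, the balls of one patch are disjoint, and the patches $V_\alpha(1)$ cover $\Omega_M$.

\subsection{Diverting the flow}

\begin{lemma}
\label{lem divert}
For all indices $\alpha,\beta$ there exist maps $\vc f_{\alpha\beta},\vc g_{\alpha\beta}\colon\Omega_M\to\R^n$, of finite type of degree one, which are supported in $V_\beta(3)$, vanish in $V_\alpha(3)$, and satisfy
\begin{equation}
\label{positive}
\sum_\beta[\nabla\vc f_{\alpha\beta},\nabla\vc g_{\alpha\beta}]\geq
\begin{cases}
0&\text{in }\Omega_M,\\
1&\text{in }\Omega_M\setminus V_\alpha(30).
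\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta$ be smooth and non-decreasing, with $\zeta=0$ on $[0,15]$ and $\zeta=1$ on $[30,\infty)$. Let $\boldsymbol\Phi_\alpha$ be the identity outside $V_\alpha(30)$. In a ball $B_{Q,j}(30)$ of this patch, with centre $\vc x_0$, set
\[
\boldsymbol\Phi_\alpha(\vc x):=\vc x_0+\zeta\Bigl(\frac{|\vc x-\vc x_0|}{\rho r_Q}\Bigr)(\vc x-\vc x_0).
\]
This map is smooth and sends each ball into itself, and $\det\nabla\boldsymbol\Phi_\alpha\geq0$. Define $\vc v_\alpha:=(\cof\nabla\boldsymbol\Phi_\alpha)^T\,\vc v\circ\boldsymbol\Phi_\alpha$. By the Piola identity,
\[
\nabla\cdot\vc v_\alpha=\det\nabla\boldsymbol\Phi_\alpha\;(\nabla\cdot\vc v)\circ\boldsymbol\Phi_\alpha\geq0.
\]
Furthermore $\vc v_\alpha=\vc 0$ in $V_\alpha(15)$, because $n\geq2$, and $\vc v_\alpha=\vc v$ outside $V_\alpha(30)$. In each ball, the rescaled difference $\vc v_\alpha-\vc v$ is determined by the rescaled restriction of $\vc v$ to $Q^*$. So $\vc v_\alpha$ has finite type of degree one.

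Let $\vartheta\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$, and supported in $(-\infty,2)$. For $\beta=(c',j')$ put $\vartheta_\beta:=\sum_{Q\in\Wh_{c'}}\vartheta(|\bxi_Q-\vc a_{j'}|/\rho)$, so that $\sum_\beta\vartheta_\beta\geq1$. We define
\[
\vc f_{\alpha\beta}:=\frac{\vartheta_\beta}{\sum_{\beta'}\vartheta_{\beta'}}\,\vc v_\alpha,\qquad\vc g_{\alpha\beta}:={\sum_Q}'\,r_Q\,\vartheta\Bigl(\frac{|\bxi_Q-\vc a_{j'}|}\rho-1\Bigr)\bxi_Q,
\]
where the last sum is over those $Q\in\Wh_{c'}$ for which $B_{Q,j'}(3)$ does not meet $V_\alpha(3)$.

The sides of overlapping enlarged cubes differ by a factor of at most two. Hence a ball of $V_\beta(3)$ which meets $V_\alpha(3)$ lies in $V_\alpha(15)$, and $\vc f_{\alpha\beta}$ vanishes on it. This proves the statements on supports, and shows that $\nabla\vc g_{\alpha\beta}=\mt 1$ on the support of $\vc f_{\alpha\beta}$. As $[\mt A,\mt 1]=(n-1)\tr\mt A$, the left-hand side of \eqref{positive} equals $(n-1)\nabla\cdot\vc v_\alpha$.
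\end{proof}

\subsection{Labels and harmonic fields}

The gradient of a map of finite type ranges over finitely many smooth sheets. In general these sheets branch, because the same piece of the map can be continued in several ways, and branching is an obstacle to condition (B). We separate the sheets by means of fields which have no compact support, but which solve an elliptic equation.

Let us say that two cubes of $\Wh$ are equivalent if they have in common:
\begin{itemize}
\item their colour;
\item the rescaled restrictions to $Q_0^*$ of all the maps $\vc f_{\alpha\beta},\vc g_{\alpha\beta}$;
\item the relative positions and colours of all cubes $Q'$ with $2Q'\cap Q^*\neq\varnothing$.
\end{itemize}
There are finitely many equivalence classes. We number them $1,\dots,T$, and call the number $\sigma(Q)$ of the class of $Q$ its \emph{label}. Here $T$ may depend on $\Omega_M$.

Let $k>n$ be an integer, to be chosen. For $l=2,\dots,n$, the function
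\[
p_l(\bxi):=(\xi_1+\mathrm i\xi_l)^{2k}\,|\bxi|^{2-n-4k}
\]
is harmonic in $\R^n\setminus\{\vc 0\}$, being the Kelvin transform of a harmonic polynomial. Let $\chi\colon\R^n\to[0,1]$ be smooth, vanish near $\vc 0$, and equal $1$ for $|\bxi|\geq\frac15$. We set $\vc p:=(1-\chi,\chi p_2,\dots,\chi p_n)$, with values in $\R\times\mathbb C^{n-1}=\R^{2n-1}$, and
\[
\vc h^c:=\sum_{Q\in\Wh_c}\sigma(Q)\,r_Q^{-k}\,\vc p(\bxi_Q),\qquad\vc h:=(\vc h^c)_c,\qquad\vc h_Q(\bxi):=r_Q^k\,\vc h(\vc x_Q+r_Q\bxi).
\]

\begin{lemma}
\label{lem h}
For $k$ large enough, $\vc h$ is smooth in $\Omega_M$, and the maps $\vc h_Q$ are bounded in $C^2(2Q_0)$ uniformly in $Q$. If $Q$ has colour $c$ and label $\sigma$, then in $Q_0^*$
\begin{gather}
\label{pde}
\Delta\vc h_Q^c=\sigma\Delta\vc p,\qquad\Delta\vc h_Q^{c'}=\vc 0\quad\text{for }c'\neq c,\\
\label{read}
|\vc h_Q^c-\sigma\vc p|\leq\tfrac14|\vc p|,\qquad\vc p\neq\vc 0.
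\end{gather}
\end{lemma}

\begin{proof}
For $|\bxi|\geq\frac14$ we have $|\vc p|\leq C|\bxi|^{-2k}$, with $C=C(n)$, and $|\nabla^i\vc p|\leq C_{i,k}|\bxi|^{-2k-i}$. By \eqref{w2} and Lemma~\ref{lem omega}, the contribution of a cube $Q'\neq Q$ to $\vc h_Q$ is harmonic in $Q_0^*$, and is bounded there by
\[
CT\Bigl(\frac{r_Qr_{Q'}}{|\vc x-\vc x_{Q'}|^2}\Bigr)^k\leq CT\bigl(C_0\,\omega(Q,Q')\bigr)^k.
\]
Its derivatives obey the same bound, with constants depending also on $k$ and on their order. As $k>n$, the series converges with all derivatives, with bounds uniform in $Q$. This gives \eqref{pde} and $|\nabla^i\vc h|\leq C_{i,k}T\delta^{-k-i}$ in $\Omega_M$, whence the bound in $C^2(2Q_0)$.

If $Q'\neq Q$ also has colour $c$, then $C_0\,\omega(Q,Q')\leq(2n^2)^{-1}$. Therefore
\[
|\vc h_Q^c-\sigma\vc p|\leq C(n)\,T\,(2n^2)^{-k}\qquad\text{in }Q_0^*.
\]
On the other hand, $\max_l(\xi_1^2+\xi_l^2)\geq|\bxi|^2/n$, and $|\bxi|^2\leq n$ in $Q_0^*$. So $|\vc p|\geq\kappa(n)\,n^{-2k}$ there, and \eqref{read} holds once $2^k$ is large compared with $T$.
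\end{proof}

From now on $k$ is fixed as in Lemma~\ref{lem h}.

\subsection{The displacement and the wells}

Let $w_{Q,s}$, $s=0,1,2,\dots$, be the scalar functions in the finite list
\[
1,\quad\xi_1,\dots,\xi_n,\quad\text{the entries of }\vc h_Q(\bxi),\quad\text{the entries of }\nabla\vc h_Q(\bxi).
\]
Fix $\psi\in C_c^\infty(2Q_0)$ equal to $1$ on $Q_0^*$. We define $\vc z$ in $\Omega_M$ as the map whose components are all the $\vc f_{\alpha\beta}$, all the $\vc g_{\alpha\beta}$, and, for every colour $c$ and every $s$,
\begin{equation}
\label{charts}
\sum_{Q\in\Wh_c}r_Q\,\psi(\bxi_Q)\,w_{Q,s}(\bxi_Q)\qquad\text{and}\qquad\sum_{Q\in\Wh_c}r_Q\,\psi(\bxi_Q)\,w_{Q,s}(\bxi_Q)\,\bxi_Q.
\end{equation}
The number $m_*$ of scalar components depends on $n$ only. The map $\vc z$ is smooth in $\Omega_M$, with $|\vc z|\leq C\delta$ and $|\nabla\vc z|\leq C$. So its extension by zero is Lipschitz on $\R^n$. We set
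\[
K:=\overline{\nabla\vc z(\Omega_M)},\qquad K_0:=K\cup\{\mt 0\},\qquad K_\alpha:=\overline{\nabla\vc z(V_\alpha(30))}.
\]

Let $N_\alpha$ be the quadratic null Lagrangian on $\R^{m_*\times n}$ for which $N_\alpha(\nabla\vc z)$ is the left-hand side of \eqref{positive}. It involves only the rows belonging to the maps $\vc f_{\alpha\beta},\vc g_{\alpha\beta}$ with first index $\alpha$, which we call the \emph{$\alpha$-rows}. By continuity,
\begin{equation}
\label{Nalpha}
N_\alpha\geq0\quad\text{on }K_0,\qquad N_\alpha\geq1\quad\text{on }K\setminus K_\alpha.
\end{equation}
The balls $B(\vc a_j,30\rho)$ have no common point, so no point lies in every $V_\alpha(30)$. Hence also
\begin{equation}
\label{Nsum}
\sum_\alpha N_\alpha\geq1\qquad\text{on }K.
\end{equation}

We next describe $K_\alpha$, for $\alpha=(c,j)$. Given $\mt G\in\R^{m_*\times n}$, let $\vc d_s(\mt G)$ be the row, and $\mt B_s(\mt G)$ the $n\times n$ block, which correspond to the two maps in \eqref{charts} for the colour $c$. For each scalar component $h^i$ of $\vc h$, let $\mt D_i(\mt G)$ be the $n\times n$ block formed by the rows $\vc d_s$ corresponding to $\partial_1h^i_Q,\dots,\partial_nh^i_Q$.

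We write a $2$-jet of $\vc h_Q$ as $J=(J',J'')$. Here $J'=(J'_s)_{s>n}$ lists the values and first derivatives, and $J''=(\mt J''_i)_i$ lists the symmetric matrices of second derivatives. If $2Q'$ meets $Q^*$, then $\vc h_{Q'}$ is obtained from $\vc h_Q$ by a rescaling which depends on the relative position only. So, for each label $\sigma$ of colour $c$, differentiating the components of $\vc z$ gives a smooth map $\Psi_\sigma$, defined for $\bxi\in Q_0^*$ and all jets $J$, with the following property. If $\sigma(Q)=\sigma$ and $\bxi\in Q_0^*$, then
\[
\nabla\vc z(\vc x_Q+r_Q\bxi)=\Psi_\sigma(\bxi,J),\qquad\text{where $J$ is the $2$-jet of $\vc h_Q$ at $\bxi$}.
\]
In $Q^*$ the sums \eqref{charts} of colour $c$ have a single term, and $\psi=1$. Thus every matrix $\Psi_\sigma(\bxi,J)$ satisfies
\begin{equation}
\label{blocks}
\begin{gathered}
\mt B_0=\mt 1,\qquad\mt B_l=\xi_l\mt 1+\bxi\otimes\vc e_l\quad(1\leq l\leq n),\\
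\mt B_s=J'_s\,\mt 1+\bxi\otimes\vc d_s\quad(s>n),\qquad\mt D_i=\mt J''_i.
\end{gathered}
\end{equation}
These identities express $(\bxi,J)$ as a polynomial function of the matrix, independent of $\sigma$, so that $\Psi_\sigma$ is an embedding. The equations \eqref{pde} prescribe each $\tr\mt J''_i$ as a smooth function of $\bxi$, depending on $\sigma$ only. Let $\Sigma_\sigma$ be the image under $\Psi_\sigma$ of the set of pairs $(\bxi,J)$ which satisfy them. It is a smooth submanifold.

Let $K_{\alpha,\sigma}$ be the closure of the set of values of $\nabla\vc z$ on the balls $B_{Q,j}(30)$ with $\sigma(Q)=\sigma$. On these balls $(\bxi,J)$ stays in a compact subset of the domain of $\Psi_\sigma$. Hence
\[
K_\alpha=\bigcup_\sigma K_{\alpha,\sigma},\qquad K_{\alpha,\sigma}\subset\Sigma_\sigma.
\]
By \eqref{read}, \emph{the pair $(\bxi,J')$ of a matrix in $K_{\alpha,\sigma}$ determines $\sigma$}. In particular, for fixed $\alpha$ the compact sets $K_{\alpha,\sigma}$ are disjoint.

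For $\vc a\in\R^n$, consider the quadratic null Lagrangians
\[
N^1:=\sum_{l=0}^n[\mt B_l,\mt B_l],\qquad N^2_{\vc a}:=\sum_{s>n}[\mt B_s-\vc a\otimes\vc d_s,\mt B_s-\vc a\otimes\vc d_s],\qquad N^3:=-\sum_i[\mt D_i,\mt D_i].
\]

\begin{lemma}
\label{lem local}
Let $\mt A\in K_{\alpha,\sigma}$ have coordinate $\bxi=\vc a$. Let $\mt H\neq\mt 0$ be either tangent to $\Sigma_\sigma$ at $\mt A$, or of the form $\mt G-\mt A$ with $\mt G\in K_\alpha\cup\{\mt 0\}$. Then:
\begin{enumerate}[\rm(a)]
\item $N^1(\mt H)\geq0$, and in the second case equality implies that $\mt G$ lies in $K_\alpha$ and has coordinate $\bxi=\vc a$;
\item if $N^1(\mt H)=0$, then $N^2_{\vc a}(\mt H)\geq0$;
\item if $N^1(\mt H)=N^2_{\vc a}(\mt H)=0$, then $N^3(\mt H)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A computation gives $[\mt 1,\mt 1]=n(n-1)$ and
\[
[\xi_l\mt 1+\bxi\otimes\vc e_l,\;\xi_l\mt 1+\bxi\otimes\vc e_l]=(n^2+n-2)\,\xi_l^2.
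\]
If $\mt G=\mt 0$, it follows that $N^1(\mt H)\geq n(n-1)>0$, and there is nothing more to prove.

In the remaining cases let $(\dot\bxi,\dot J)$ denote the difference of the coordinates of $\mt G$ and $\mt A$, or the coordinates of the tangent vector. By \eqref{blocks}, $N^1(\mt H)=(n^2+n-2)|\dot\bxi|^2$, which proves (a). If $\dot\bxi=\vc 0$, then $(\mt B_s-\vc a\otimes\vc d_s)(\mt H)=\dot J'_s\,\mt 1$. So $N^2_{\vc a}(\mt H)=n(n-1)|\dot J'|^2$, which proves (b).

Suppose finally that $\dot\bxi$ and $\dot J'$ vanish. In the second case this implies that $\mt G\in K_{\alpha,\sigma}$. So in both cases \eqref{pde} gives $\tr\dot{\mt J}''_i=0$, and $\mt H\neq\mt 0$ gives $\dot J''\neq0$. As the $\dot{\mt J}''_i$ are symmetric, $N^3(\mt H)=\sum_i|\dot{\mt J}''_i|^2>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to show that $K$ and $\vc z$ are as in (iii). We first check the hypotheses of Proposition~\ref{criterion} for $K_0$.

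\emph{Condition} (A). Let $\nu$ be admissible and supported on $K_0$, with barycentre $\mt F$. We claim that
\begin{equation}
\label{claim}
N_\alpha(\mt F)=0\qquad\text{for some }\alpha.
\end{equation}
This is clear if all the rows of $\mt F$ belonging to the maps of Lemma~\ref{lem divert} vanish. Otherwise, $\mt F$ has a non-zero row $\vc r$ which corresponds to a component $u$ of $\vc f_{\alpha'\alpha}$ or $\vc g_{\alpha'\alpha}$, for some $\alpha',\alpha$. The function $u$ is supported in $V_\alpha(3)$, while all the maps $\vc f_{\alpha\beta},\vc g_{\alpha\beta}$ vanish there. So every $2\times2$ minor formed from the row of $u$ and an $\alpha$-row vanishes on $K_0$. Since $\nu$ is admissible, it vanishes at $\mt F$ as well. All the $\alpha$-rows of $\mt F$ are therefore multiples of $\vc r$, and \eqref{claim} follows.

Now $\int N_\alpha\dd\nu=N_\alpha(\mt F)=0$, and \eqref{Nalpha} shows that $\supp\nu\subset K_\alpha\cup\{\mt 0\}$. Suppose that $\supp\nu$ has at least two points. By Lemma~\ref{lem local}(a), $N^1$ is non-negative on all differences of points of $\supp\nu$, and by \eqref{minors} it vanishes on them. Hence $\supp\nu\subset K_\alpha$, and $\bxi$ has a constant value $\vc a$ on $\supp\nu$. By (b) and \eqref{minors}, $N^2_{\vc a}$ vanishes on all differences too. By (c), $N^3$ is then positive on all non-zero differences, which contradicts \eqref{minors}.

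\emph{Condition} (B). By \eqref{Nsum}, $\mt 0$ is isolated in $K_0$, and for $\mt A=\mt 0$ we can take $\Sigma=\{\mt 0\}$ and $N_{\mt A}=\sum_\alpha N_\alpha$.

Let $\mt A\in K$. As there are finitely many patches and labels, there are $\alpha=(c,j)$ and $\sigma$ such that $\mt A$ is a limit of values of $\nabla\vc z$ on balls $B_{Q,j}(1)$ with $Q\in\Wh_c$ and $\sigma(Q)=\sigma$. Thus $\mt A\in K_{\alpha,\sigma}$, and its coordinate $\bxi=\vc a$ satisfies $|\vc a-\vc a_j|\leq\rho$. The $\alpha$-rows of $\Psi_\sigma(\bxi,J)$ vanish for $|\bxi-\vc a_j|<3\rho$. Consequently
\[
N_\alpha(\mt A)=0,\qquad N_\alpha=0\ \text{ on }T_{\mt A}\Sigma_\sigma,\qquad N_\alpha(\mt G-\mt A)=N_\alpha(\mt G)\ \text{ for all }\mt G.
\]
By \eqref{Nalpha}, the points of $K_0$ near $\mt A$ lie in $K_\alpha$, and hence in $K_{\alpha,\sigma}\subset\Sigma_\sigma$. It follows that the set
\[
\mathcal D:=\bigl\{\mt H/|\mt H|\colon\mt H\in(K_0-\mt A)\cup T_{\mt A}\Sigma_\sigma,\ \mt H\neq\mt 0\bigr\}
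\]
is compact. By \eqref{Nalpha} and Lemma~\ref{lem local}, at each point of $\mathcal D$ the numbers $N_\alpha$, $N^1$, $N^2_{\vc a}$, $N^3$ are not all zero, and the first non-zero one is positive. We apply \eqref{finsler} on $\mathcal D\cap\{N_\alpha=N^1=0\}$, then on $\mathcal D\cap\{N_\alpha=0\}$, and then on $\mathcal D$. This yields in turn $\Lambda_2$, $\Lambda_1$, $\Lambda_0$ such that
\[
N_{\mt A}:=\Lambda_0N_\alpha+\Lambda_1N^1+\Lambda_2N^2_{\vc a}+N^3>0\qquad\text{on }\mathcal D.
\]

\emph{Conclusion.} By Proposition~\ref{criterion}, $K_0$ is the zero set of a regular polyconvex energy. Since $-\sum_\alpha N_\alpha$ is quasiconvex, \eqref{Nsum} gives $\mt 0\notin K^{qc}$. The map $\vc z$ is smooth away from $\partial\Omega_M$. By \eqref{blocks}, the oscillation of $\nabla\vc z$ on a cube of $\Wh$ is at least $1$, and every neighbourhood of a point of $\partial\Omega_M$ contains such a cube. So the singular set is exactly $\partial\Omega_M$.
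\end{proof}

\section{Singular minimisers and jump conditions}
\label{consequences}

We begin with the consequences for regularity.

\begin{corollary}
\label{cor sing}
Let $n\geq2$ and $s\in[0,n)$. There exist a regular polyconvex energy $W$ on $\R^{m_*(n)\times n}$, and a Lipschitz map which minimises $\int_\Omega W(\nabla\vc z)\dd\vc x$ on every bounded open set $\Omega\subset\R^n$, whose singular set is nonempty, compact and of Hausdorff dimension $s$. The singular set can also be taken to be a point, a sphere or a hyperplane.
\end{corollary}

\begin{proof}
By Theorem~\ref{main} and Remark~\ref{rk min}, it suffices to find open sets which satisfy (J) and have the required boundary. The complement of a closed convex set, other than $\varnothing$ and $\R^n$, satisfies (J), as one sees by moving along outer normal rays. This gives the last statement and the case $s=0$.

For $s>0$ let $\lambda:=2^{-n/s}\in(0,\frac12)$. Starting from a unit cube, replace each cube by its $2^n$ corner cubes of relative side $\lambda$, and iterate. The limit set $S$ has dimension $s$. For a cube $P$ of generation $i$, let $P^+$ be the closed concentric cube of side $(2-2\lambda)\lambda^i$. The enlarged children of $P$ are disjoint and lie in the interior of $P^+$. Removing their interiors from $P^+$ leaves a polyhedron $D_P$, which is connected because $n\geq2$, and is at distance at least $\kappa\lambda^i$ from $S$.

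The sets $D_P$ are all similar, so any point of $D_P$ can be joined to $\partial P^+$ by a path in $D_P$ of length at most $C\lambda^i$. We concatenate such paths through the ancestors of $P$, and end with an outer normal ray of the largest enlarged cube. This proves (J) for $\R^n\setminus S$.
\end{proof}

The half-space gives the result on jump conditions.

\begin{corollary}
\label{cor had}
Let $n\geq2$. There exist a compact set $K\subset\R^{m_*(n)\times n}\setminus\{\mt 0\}$ and a Lipschitz map $\vc z$ with
\[
\vc z=\vc 0\quad\text{for }x_n\leq0,\qquad\nabla\vc z\in K\quad\text{for }x_n>0,
\]
such that $K\cup\{\mt 0\}$ is polyconvex, has no rank-one connections, and supports no homogeneous gradient Young measures other than Dirac masses. In particular, $\{\mt 0\}$ and $K$ are homogeneously incompatible, but are not incompatible.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} to $\{x_n>0\}$, and use \eqref{jensen}.
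\end{proof}

\begin{remark}
Under the regular moving mask hypothesis of \cite{DP}, the displacement gradient has rank at most one. By \eqref{blocks}, ours has rank $n$ throughout the martensite. So, for a general number of components, that hypothesis cannot be replaced by smoothness or polyconvexity assumptions on the energy.
\end{remark}

The failure of the jump condition persists under frame indifference, incompressibility and invertibility. To see this we use geometric rigidity (\cite{FJM} for $p=2$, and \cite{CS} for $1<p<\infty$): for every $\vc y\in W^{1,p}$ on the unit ball of $\R^d$, with values in $\R^d$, there is $\mt R\in SO(d)$ with $\|\nabla\vc y-\mt R\|_{L^p}\leq C(d,p)\|\dist(\nabla\vc y,SO(d))\|_{L^p}$.

\begin{theorem}
\label{thm frame}
For some $d$ there exist a compact set $K_M=SO(d)K_M\subset\{\det=1\}$, disjoint from $SO(d)$, and a bi-Lipschitz map $\vc y\colon\R^d\to\R^d$ with the following properties. The map $\vc y$ is the identity on one side of a hyperplane, and $\nabla\vc y\in K_M$ on the other. Every homogeneous gradient Young measure supported on $SO(d)\cup K_M$ is a Dirac mass.
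\end{theorem}

\begin{proof}
Let $K,\vc z,W$ be given by Theorem~\ref{main} for a half-space, and let $d:=n+m_*$. For a small $\eps>0$ set
\[
\mt L(\mt A):=\begin{pmatrix}\mt 0&\mt 0\\ \mt A&\mt 0\end{pmatrix},\qquad K_M:=SO(d)\bigl(\mt 1+\eps\mt L(K)\bigr),\qquad\vc y(\vc x,\vc x'):=(\vc x,\vc x'+\eps\vc z(\vc x)).
\]
A matrix in $SO(d)\cup K_M$ has the form $\mt G=\mt R(\mt 1+\eps\mt L(\mt A))$ with $\mt R\in SO(d)$ and $\mt A\in K\cup\{\mt 0\}$. The lower left block of $\mt G^T\mt G$ is $\eps\mt A$, so $\mt A$ and $\mt R$ are continuous functions of $\mt G$. Only the last statement needs further proof.

Let $\nu$ be a homogeneous gradient Young measure on this set. We denote by $\langle\cdot\rangle$ averages, and by $\|\cdot\|_p$ norms, with respect to $\nu$. Put $\mt A':=\mt A-\langle\mt A\rangle$ and $v:=\|\mt A'\|_2^2$. Since $\langle W(\mt A)\rangle=0\leq W(\langle\mt A\rangle)$, and $g$ in \eqref{upc} is locally Lipschitz, Jensen's inequality gives
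\begin{equation}
\label{cov}
v\leq C\,|\langle\vc M(\mt A')\rangle|.
\end{equation}
The law of $\tilde{\mt G}:=\mt G(\mt 1+\eps\mt L(\langle\mt A\rangle))^{-1}=\mt R(\mt 1+\eps\mt L(\mt A'))$ is again a homogeneous gradient Young measure. We apply geometric rigidity to a generating sequence. After a fixed rotation, this gives $\|\mt R-\mt 1\|_p\leq C\eps\|\mt A'\|_p$ for $p=2$ and $p=4$; the rotation found for $p=2$ serves for $p=4$ too, by the triangle inequality. As $|\sym(\mt R-\mt 1)|\leq|\mt R-\mt 1|^2$ and $\mt A'$ is bounded, we obtain
\begin{equation}
\label{lin}
\bigl\|\sym(\tilde{\mt G}-\langle\tilde{\mt G}\rangle)-\eps\sym\mt L(\mt A')\bigr\|_2\leq C\eps^2v^{1/2}.
\end{equation}

Let $\mt S=\sym(\vc a\otimes\vc b)$, and denote by $\mt S_{11}$ and $\mt S_{21}$ its upper left and lower left blocks. If $\mt S_{11}=\mt 0$, then the first $n$ entries of $\vc a$ or those of $\vc b$ vanish, and so $\mt S_{21}$ has rank at most one. By \eqref{finsler}, for each $\tau>0$ there is thus $\Lambda$ such that
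\[
\pm M(\mt S_{21})\leq\tau|\mt S|^2+\Lambda|\mt S_{11}|^2
\]
for all such $\mt S$ and every $2\times2$ minor $M$. Rank-one convex quadratic forms are quasiconvex. So the same inequality holds in the mean for $\mt S=\sym(\tilde{\mt G}-\langle\tilde{\mt G}\rangle)$. Together with \eqref{cov} and \eqref{lin}, this yields
\[
v\leq C(\tau+\eps+\Lambda\eps^2)\,v,
\]
with $C$ independent of $\nu$, $\tau$ and $\eps$. Choosing first $\tau$ and then $\eps$ small, we find $v=0$. Hence $\mt A$ and $\mt R$ are constant $\nu$-a.e.
\end{proof}

\section{Open questions}

We made no attempt to keep $m_*(n)$ small. By \cite{KS}, the conclusion of Corollary~\ref{cor had} is impossible for $2\times2$ matrices. We do not know whether Corollaries~\ref{cor sing} and~\ref{cor had} hold for $m=n=3$, or whether the set $K$ in Corollary~\ref{cor had} can be finite. A Hadamard condition for Lipschitz deformations in three-dimensional elasticity may therefore still hold, but its proof would have to use the dimension or the particular structure of the wells.

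Finally, Kristensen and Mingione \cite{KM} prove that singular sets of Lipschitz minimisers are uniformly porous. Theorem~\ref{main} realises the boundary of every open set satisfying \eqref{hardy}. It is natural to ask whether every uniformly porous compact set occurs. For a set such as the Sierpi\'nski carpet, Theorem~\ref{main} shows that this cannot be achieved by a state of the kind considered here, which vanishes on its singular set.

\end{document}
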